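# Deterministic Büchi automata are learnable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomised polynomial-time algorithm that learns deterministic Büchi and co-Büchi automata from membership and equivalence queries. It extends to deterministic parity automata with any fixed number of priorities, and to minimal history-deterministic co-Büchi automata. We also prove that no polynomial-time learner can keep deterministic co-Büchi hypotheses polynomial in the size of the target alone.

## 1. Introduction

In Angluin's model [1], a learner must identify a language L ⊆ Σ^ω using two kinds of query.

- A *membership query* is a lasso (u,v), and asks whether uv^ω ∈ L.
- An *equivalence query* is a hypothesis. The teacher confirms it or returns a lasso on which it is wrong.

Let n be the number of states of the target automaton, and ℓ the length of the longest counterexample received so far. At every moment, the time used should be polynomial in n, |Σ| and ℓ.

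### Previous results

Maler and Pnueli [2] achieved this for *weak* deterministic automata (see also [3]). For deterministic Büchi automata the problem has remained open; see [4, 5]. The best results I know beyond the weak class change either the size measure or the model.

- The learners of [6, 7, 8] go through DFAs or families of DFAs for lassos. These can be exponentially larger than a deterministic Büchi automaton.
- Strongly unambiguous Büchi automata are learnable with non-proper hypotheses [9]. They too can be exponentially larger.
- Michaliszyn and Otop [10] learn deterministic automata using extra queries about the runs of the hidden automaton.
- Löding and Walukiewicz [11] learn history-deterministic co-Büchi automata *passively*, from samples that contain a specially chosen characteristic set.

### New results

A *d-automaton* is a complete deterministic automaton with priorities 0,…,d on its transitions. It accepts a word if the least priority seen infinitely often is odd.

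For d=1 this is a co-Büchi automaton. Its transitions of priority 0 are *significant* and the others are *safe*. Büchi automata are handled by complementing all answers. An automaton is *history-deterministic* (HD) if its nondeterminism can be resolved online.

Our learners are randomised and never return a wrong result. *Polynomial time* means that, for every teacher and every η>0, with probability at least 1−η the learner halts and obeys a time bound poly(n,|Σ|,ℓ,log(1/η)) throughout. The learner is not given n.

**Theorem 1.** For every fixed d, d-automata are learnable in polynomial time with d-automata as hypotheses. In particular, this holds for deterministic Büchi and co-Büchi automata. These classes are also properly PAC-learnable in polynomial time with membership queries.

**Theorem 2.** If the hypotheses are chains of d HD co-Büchi automata, then in addition the number of equivalence queries and the number of states of each hypothesis are poly(n,log(1/η)). For d=1, n may be taken to be the size of a minimal HD co-Büchi automaton for L, and the learner outputs such a minimal automaton.

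The deterministic hypotheses in Theorem 1 grow with ℓ, and they may force the teacher to give very long counterexamples. Some growth of this kind is unavoidable.

**Theorem 3.** For no polynomial p is there a learner that identifies every n-state deterministic co-Büchi automaton with probability at least 1/2, in time p(n,ℓ), using deterministic co-Büchi hypotheses with at most p(n) states. This holds over a fixed alphabet and needs no complexity assumption.

Our exponents are large and depend on d. Unbounded d and derandomisation remain open.

### Approach

The starting point is the method by which Casares, Prakash and Thejaswini [12], building on [13, 14], prove HD Büchi automata succinct. They read a Büchi automaton as a co-Büchi automaton for the complement, and separate its safe components from the wiring of its significant transitions. The language constrains the safe components. The wiring can be replaced by transitions to all suitable states, and the result is still HD.

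We therefore learn only the safe components. The rewiring and copying operations studied in [12] then give Theorems 1 and 3.

The main obstacle is that an answer about uv^ω describes a cycle labelled by an unknown *power* of v. Passing to powers repeatedly makes words exponentially long. Section 4 overcomes this with a density argument.

Isolating a state by a long word is related to the pointed pairs of [11]. Our bound on the number of components resembles the analysis of Horn learning [15].

## 2. Hypotheses and tables

### Hypotheses

Let M be a complete deterministic transition system with an initial state, and let [u] be the state reached on u. A *safe system* over M is a partial deterministic transition system T whose states are labelled by states of M, compatibly with transitions. Let C(T) be the set of words uα such that α can be read forever from a state of T labelled [u].

This language has an HD co-Büchi automaton on the states of M and T, where each state of M is its own label. The safe transitions are those of T. On a letter a, every state labelled m also has significant transitions to all states labelled m·a.

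As in [11, 14], the resolver follows the oldest run of T that is still alive, breaking ties by a fixed order. It stays in M if there is none. If some run lives forever, only finitely many runs precede it, so the resolver switches finitely often.

A *chain* is a tuple H=(M,T_1,…,T_d). The *colour* of a word is the largest j such that the word lies in C(T_j), or 0 if there is none. H accepts the words of odd colour. The languages C_j=C(T_j ⊔ … ⊔ T_d) form a descending chain of co-Büchi languages, as in [16].

### Tables

We use observation tables [1, 2]. A table for a Boolean function φ consists of a prefix-closed set S of finite words and a set X of columns. The rows (φ(st))_{t∈X}, for s∈S, are pairwise distinct. Initially S={ε} and X=∅.

To *close* the table, add words sa to S as long as they have new rows. A closed table defines a transition system on S. Write ⟨x⟩ for the state reached on x. A *defect* is a pair (x,t) with φ(xt)≠φ(⟨x⟩t).

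To *process* a defect, add the columns x′t for all suffixes x′ of x, and close the table. This adds at least one row. Otherwise the transition system would be unchanged, and induction along x would give φ(xt)=φ(⟨x⟩t).

### Phases

Fix a target d-automaton D. Until the end of Section 6, assume that an upper bound n on its size is known. Let val(u,v) be 1 if uv^ω∈L and 0 otherwise. Congruences are modulo 2. Put

N=n², Λ=2n², B=(d+2)N.

The system M comes from a table for membership in L whose columns are lassos. Different rows have different residual languages, so M has at most n states. We identify its states with their access words.

Whenever the rest of the algorithm queries (u,v), it also queries ([u],v). A disagreement is a *conflict*. The learner then processes this defect, discards everything except the table of M, and starts a new *phase*. There are at most n phases. Below we describe a phase as long as no conflict occurs.

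Words are treated as paths in M, and concatenation requires matching endpoints. A *loop* is a nonempty closed path. For a loop v at m, put val(v)=val(m,v). Thus every *queried* lasso (u,v), with v a loop at [u], has value val(v).

Let P=D×M. It has at most N states. Write P(u) for the state reached on u. A path *cycles at* p if it leads from p to p in P. Let Z(u,v) be the set of transitions of P used infinitely often on uv^ω. The pigeonhole principle gives:

> **(1)** Let v be a loop at [u]. For some 1≤k≤n, the path v^k cycles at P(uv^n) and traces exactly Z(u,v). The run from P(u) on v^n uses every transition of Z(u,v).

## 3. Contexts

A *j-context* is a tuple κ=(u;e_1,…,e_j). The paths e_i are its *ears*. For a path w starting at [u], define

- v_j = we_j, and v_i = v_{i+1}^n e_i for i<j;
- u_1 = u, and u_{i+1} = u_i v_i^n.

We call v_i the *level-i loop*. The context *accepts* w if each v_i is a loop and val(u_i,v_i)≡i for 1≤i≤j. A 0-context accepts every path starting at [u]. For d=1 the only nontrivial test is whether u(we_1)^ω∈L.

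Suppose κ accepts w. Put Z_i=Z(u_i,v_i), and let c_i be the least priority in Z_i. By (1), Z_j⊆…⊆Z_1. The parities alternate, so

1 ≤ c_1 < … < c_j.

In particular j≤d. The run from P(u_{j+1}) on v_j^ω stays in Z_j.

We need three more terms.

- A (j−1)-context *certifies* a loop y if, with an empty j-th ear appended, it accepts y. Thus κ accepts w if and only if (u;e_1,…,e_{j−1}) certifies we_j.
- κ accepts w *exactly at* p if it accepts w, P(u)=p, and all of we_j,e_1,…,e_{j−1} cycle at p. The learner cannot test exactness.
- A *segment* of a loop v is a factor of v^{2n+1} that contains one of the 2n+1 copies of v.

**Lemma 4.** Let κ accept w, with j≥1. Let x be a finite prefix of v_j^ω, and put u′=u_{j+1}x and p=P(u′). For each i≤j there is a segment f_i of v_i that cycles at p and traces exactly Z_i.

Moreover, let y be a loop that cycles at p inside Z_j, with least priority c.

(a) If c≡j, then (u′;f_1,…,f_{j−1}) certifies y.

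(b) Otherwise, (u′;f_1,…,f_j) certifies y.

*Proof.* The state p lies on Z_j⊆Z_i. By (1), Z_i is traced by a closed run on v_i^k with k≤n. Going twice around this run from p gives f_i.

In either test all the loops cycle at p. Since c≥c_j, the loop ending in f_i has least priority c_i≡i. The innermost loop y has the required parity by assumption. ∎

### Cores

Cores are needed only for d>1. Any loop is a *core of rank 0*. A loop z is a *core of rank r+1* if it comes with a factor y^n, where y is a core of rank r and val(y)≠val(z).

A core of rank greater than d yields a conflict. To find it, write z=xy^n x′ and let u be the access word of its starting state. Query (u,z), then (uz^n x,y), and continue down the nested cores. By (1), the corresponding sets Z are nested. Without a conflict their values alternate, which requires d+2 priorities. The learner makes these queries whenever a rank exceeds d, so we may assume that all ranks are at most d.

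Every context kept by the learner has, in each ear e_i, a designated factor z_i^n, where z_i is a core with val(z_i)≡i. A segment of v_i contains e_i and inherits its core.

## 4. Shortening a context

**Lemma 5.** Let b_0b_1… be a 0/1 sequence with period at most Λ and mean ρ. There are indices t_0<…<t_n≤2Λ, with t_n−t_0≤Λ, such that for all a<a′,

Σ_{t_a ≤ i < t_{a′}} b_i ≥ ρ(t_{a′}−t_a) − 1/2.

*Proof.* The function σ(t)=Σ_{i<t}b_i−ρt is periodic and changes by at most 1 per step.

Suppose max σ−min σ≥n. Let t_0<Λ minimise σ, and let t_a be the first later time at which σ≥σ(t_0)+a. Then σ(t_a)<σ(t_0)+a+1. So these times are distinct, they lie within one period, and σ increases along them.

Otherwise, cover the range of σ by 2n intervals of length 1/2. Among the 2n²+1 times 0,…,Λ, some n+1 have their values in the same interval. ∎

**Lemma 6.** There is a procedure Shorten_j with the following behaviour. Given a j-context accepting xgy, with y nonempty, it either finds a conflict or returns a path g′ with |g′|<N and a j-context accepting xg′y. If z is the returned level-j core, the returned level-j loop has length at most

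ΛN(|xy|+n|z|+1).  **(2)**

Each lower loop of the returned context is the loop returned by a call of Shorten at that level.

*Proof.* We use induction on j, with nothing to do at level 0. The running time is bounded in Lemma 9.

In the loop xgye_j, *protect* the letters of x, of y and of the designated z^n. The other letters are *free*. A *cut* deletes a nonempty factor of free letters that is a loop in M. A *pass* is any result of applying cuts to xgye_j.

A pass is *long* if it has N consecutive free letters. On a long pass, every run of P repeats a state along those letters. So some cut preserves the endpoint of that run and only removes transitions from it.

We maintain a product V of at most Λ passes, and a (j−1)-context certifying V. Initially V=xgye_j. At the start, and after every change of V, we call Shorten_{j−1} with the whole path V^n protected. The returned context accepts V^n. One more query confirms that it certifies V, or finds a conflict.

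Work in rounds. At the start of a round, let λ be the greatest length of a long pass in V. During the round, call a pass *bad* if it is long and has length λ, and *good* otherwise. Suppose the fraction ρ of good passes in V is less than 1.

Apply Lemma 5 to the passes of V^ω, writing 1 for a good pass. Follow the run from P(u_{j+1}) on V^ω. All pass boundaries have the same M-state, so two of the n+1 selected boundaries have the same state p of P. Write p=P(u′), where u′ ends at the first of these two boundaries.

Between the two boundaries lie μ≤Λ passes, of which at least ρμ−1/2 are good. If one of them is bad, cut it without changing the endpoint of its run, which makes it good. We obtain a loop U that cycles at p inside Z_j and satisfies:

> **(3)** The fraction of good passes in U is 1 or at least ρ+1/(2Λ).

Take the segments f_i from Lemma 4. There are two cases.

**(A)** The least priority of U from p is congruent to j. Then (u′;f_1,…,f_{j−1}) certifies U, and we replace V by U.

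**(B)** Otherwise val(u′,U)≢j. The loop z′=U^n f_j cycles at p with least priority c_j. So (u′;f_1,…,f_{j−1}) certifies (z′)^{n+1}. Since U contains z^n, the loop z′ is a core whose rank exceeds that of z by two. Also (z′)^{n+1} has the form xg″ye, where e ends with (z′)^n. We restart the procedure with this ear and the core z′.

The learner does not know the run, so it enumerates the two boundaries, the cut and the segments. It takes any choice that satisfies (3) and passes one of two tests:

- for (A), that U is certified;
- for (B), that val(u′,U)≢j and (z′)^{n+1} is certified.

We have shown that such a choice exists. The choice actually taken need not reflect the run considered above. This does no harm, because the invariant and the progress depend only on the properties tested.

By (3), a round has at most 2Λ steps. Each round decreases the greatest length of a long pass. Restarts increase the rank, so there are at most d of them. Hence the procedure reaches a product V with no long pass.

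The first pass of V begins with xg′y, where |g′|<N. The rest of V is the new ear e_j. A pass with π protected letters that is not long has length at most N(π+1), which gives (2). ∎

For d=1 every cycle inside Z_1 has priority 1, so case (B) is omitted.

## 5. The learner

A phase keeps sets G_1,…,G_d of contexts, initially empty, where G_j consists of j-contexts. The phase is divided into *epochs*, during which these sets are fixed. Define

F_j(w)=1 if and only if some context in G_j accepts w.

Fix the parameters

I=n(dNB+1), E=⌈B² ln(2Id(N+1)N)⌉.

### Anchors

An epoch starts with no anchors. A *level-j anchor* consists of

- a nonempty path h, its *history*;
- a j-context accepting h;
- a table for the function φ(x)=F_j(hx) on finite words.

The table defines a DFA A in which a state s is accepting when φ(s)=1. A word on which A and φ disagree gives a defect, with t=ε.

If the table ever reaches B+1 rows, stop closing it and *extend* the anchor:

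1. Choose a pair of distinct rows uniformly at random, and take a column t on which they differ.
2. Let s be the member of the pair with F_j(hst)=1.
3. Replace h by hst, record a context of G_j that accepts it, and reset the table.

Thus A always has at most B states.

### The hypothesis

For each anchor, take the part of M×A reachable from (endpoint of h, ε). Keep the pairs whose A-component can reach an accepting state. Let T_j be the disjoint union of these systems over all level-j anchors. The learner submits H=(M,T_1,…,T_d).

### Processing a counterexample

Replace the counterexample (u,v) by (uv^n,v^k), for a suitable k≤n, so that its period is a loop. Call it (u,v) again and query it. Let j be its colour in H. Then val(v)≢j. Put w=v^B.

**Step 1: find a (j+1)-context accepting w.** If j=0, take (u;v^n), with core v.

If j≥1, some level-j anchor, with history h and DFA A, reads v^ω from a state labelled [u]. Choose a word s leading to this state, and a word t such that A accepts sv^n t. We can take |s|≤nB and |t|≤B. If F_j(hsv^n t)=0, process this defect and ask the next equivalence query.

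Otherwise some κ∈G_j accepts hsv^n t. With the notation of Section 3 for κ, put u′=u_{j+1}hsv^n. By (1), some v^k with k≤n cycles at P(u′) inside Z_j. Query (u′,v). Unless there is a conflict, the least priority of this cycle is not congruent to j. By Lemma 4(b), a context

(u′; f_1,…,f_j, v^{k(B+n)−B})

accepts w. In particular j<d. Find such a context by trying all k and all segments. The core of the last ear is v, with rank 0.

**Step 2: try to attach w to an existing anchor.** Consider each history h at level j+1 and all κ,κ′∈G_{j+1}, with last ears e,e′. Test whether κ or κ′, with its last ear replaced by e′he, accepts hew. In the new ear, designate whichever of the two cores has the higher rank.

If a test succeeds, apply Shorten with h and w protected. This gives a context accepting hgw, with |g|<N.

- If F_{j+1}(hgw)=0, end the epoch.
- Otherwise process gw as a defect of this anchor.

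In the second case gw is indeed a defect. If A accepted gv^B, it would repeat a state at two boundaries of v. Then v^ω would be readable in T_{j+1} from a state labelled [u], although the counterexample has colour j.

**Step 3.** If no test in Step 2 succeeds, create a level-(j+1) anchor with history w and the context from Step 1.

### Ending an epoch

An epoch ends when one of the following happens.

- **(E1)** An anchor has been extended E times.
- **(E2)** Some level has N+1 anchors.
- **(E3)** Step 2 ends it.

The learner then *repairs* every history, and in case (E3) also the path hgw. To repair a path at level j, apply Shorten_j to its context with the whole path protected. Using the notation of Section 3 for the result, add to G_j all contexts

(u_{j+1};f_1,…,f_j), where each f_i is a segment of v_i.

The anchors are then discarded.

## 6. Analysis

The *profile* of a path from a state p of P consists of its endpoint and its least priority, taken to be ∞ for the empty path. There are at most B profiles. Whether a given context accepts a path exactly at p depends only on the profile of the path from p.

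Let K_j be the set of pairs (p,π) such that some context in G_j accepts, exactly at p, a path with profile π. This set has at most NB elements and never shrinks during a phase.

Say that p *survives* w at level j if every prefix of w is accepted exactly at p by some context in G_j.

**Lemma 7.** If no state survives w, then repairing w strictly enlarges K_j.

*Proof.* After shortening, put p=P(u_{j+1}). By (1), some v_j^k with k≤n cycles at p. For a prefix w′ of w, write v_j^{2k}=w′e. Then e is a segment of v_j. By Lemma 4(a), one of the added contexts accepts w′ exactly at p.

So p now survives w. It did not survive before, so some prefix contributes a new pair to K_j. ∎

**Lemma 8.** With probability at least 1/2, the learner succeeds within I epochs in total. Each epoch uses poly(n) equivalence queries.

*Proof.* We show that, apart from an unlikely event, each of (E1)–(E3) supplies a repaired path with no survivor.

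*Case (E3).* No context in G_{j+1} accepts hgw, so this path has no survivor.

*Case (E2).* We claim that the histories at one level have disjoint sets of survivors. Extending a history only shrinks its set. So consider the creation of an anchor w, and suppose that p survives both w and an existing history h.

Take contexts κ and κ′ accepting h and w exactly at p, with last ears e and e′. The loops he and we′ cycle at p. Their least priorities c and c′ have the same parity. Hence (he)(we′)(he) cycles at p with least priority min(c,c′). The lower ears of the context attaining this minimum certify it. So Step 2 would have succeeded, and the claim follows.

Since P has at most N states, one of the N+1 histories has no survivor.

*Case (E1).* Suppose p survives h just before an extension. Among the B+1 rows there are two, s and s′, such that hs and hs′ have the same profile from p. Conditionally on the past, this pair is chosen with probability at least 1/B².

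In that event, say F_j(hst)=1 and F_j(hs′t)=0. The two paths have the same profile from p, so neither is accepted exactly at p. Thus p does not survive the new history.

Therefore the probability that a given anchor completes E extensions and still has a survivor is at most N·exp(−E/B²). The first I epochs contain at most Id(N+1) anchors. By the choice of E, with probability at least 1/2 this happens to none of them.

In that case, by Lemma 7, every epoch that ends without success or a conflict enlarges some K_j. So a phase has at most dNB+1 epochs, and there are at most n phases.

Finally, every counterexample creates an anchor, adds a row, or ends the epoch or phase. An epoch has at most d(N+1) anchors, and each receives at most EB new rows. ∎

**Lemma 9.** For fixed d, the first I epochs take time polynomial in n, |Σ| and ℓ.

*Proof.* The defects given to anchors have the form sv^n t or gv^B with |g|<N. Their length is at most poly(n)·ℓ, regardless of the sets G_j. Rows have length at most B, and a history is extended at most E times. So all histories, and all paths on which some F_j is evaluated, have polynomial length.

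We bound the level-i loops by downward induction on i. Let W_i bound the lengths just mentioned and, if i<d, the lengths of the n-th powers of all level-(i+1) loops. By induction W_i is polynomial.

Let Y_r be the greatest length of a designated level-i core of rank at most r. Call a length *r-bounded* if it is at most q·(W_i+Y_r), for a sufficiently large fixed polynomial q. Consider the level-i loops and ears whose core has rank at most r.

1. A loop returned by Shorten_i is r-bounded, by (2).
2. Consider an ear that is returned, stored in some G_j, or tried by Shorten_j with j>i. It is a factor of the (2n+1)-th power of a returned loop with the same core, so it is r-bounded.
3. An ear made in Step 1 is either a polynomial power of the counterexample's period, or a segment of a loop formed from a stored ear and a path of length at most W_i. So it is r-bounded.
4. Every loop formed outside Shorten_i consists of at most three such ears and at most three paths of length at most W_i. Its core has the highest rank among those of its ears. So it is r-bounded.
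5. Inside Shorten_i, no pass is longer than the input loop or, after a restart, than z^{n+1} for the current core z. Every candidate loop is at most O(n²Λ) times as long as this. So it is r-bounded, and so is a new core of rank r+2.

Thus Y_0≤nℓ and Y_{r+2}≤q·(W_i+Y_r). Designated cores have even rank at most d, so all level-i loops have polynomial length.

It follows that every enumeration has polynomially many candidates, and that every repair adds polynomially many contexts. A call of Shorten makes polynomially many steps and recursive calls, and the recursion has depth at most d. So the total number of operations is polynomial.

These counts do not depend on the lengths of the prefixes u. Each operation lengthens an existing prefix by only a polynomial amount, so the prefixes also have polynomial length. The same then holds for the columns of the table of M. ∎

### Removing the knowledge of n

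Run the algorithm afresh with the guesses n=1,2,3,…. Abandon an attempt if M exceeds n states, if I epochs have passed, or if a search that should succeed fails.

The bounds on time and on the number of queries use only these limits and the properties tested. So they also hold for wrong guesses. By Lemma 8, each sufficiently large guess succeeds with probability at least 1/2, whatever happened earlier. Hence, with probability at least 1−η, the last guess exceeds the size of D by at most ⌈log₂(1/η)⌉.

Each hypothesis is built from at most n+d(N+1)nB states. This proves Theorem 2 for deterministic targets.

## 7. History-deterministic targets

We use the following result of Abu Radi and Kupferman [13], which builds on [14]. HD co-Büchi automata with acceptance on transitions can be minimised in polynomial time. The minimal automaton can be taken to be

- *safe deterministic*: each state has at most one safe transition on each letter;
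- *semantically deterministic*: every state reachable on u has language u⁻¹L.

Let C be such an automaton for L. We may assume it is complete, at the cost of one state. Let it have at most n states. Then L has at most n residuals.

Run the same learner with d=1. In the analysis, let P be the safe part of C×M. Say that p *matches* u if its language is u⁻¹L and its M-component is [u]. Read "p matches u" in place of "P(u)=p". Two facts replace (1).

- If v^ω has a safe run from a state matching u, then val(u,v)=1.
- If v is a loop at [u] and val(u,v)=1, then some v^k with k≤n cycles safely at a state matching uv^n.

The first is immediate. For the second, an accepting run is eventually safe. By safe determinism it is then eventually periodic at the boundaries of v, with period at most n. The residual of uv^n recurs at these boundaries, so some state on the cycle matches uv^n.

Take Z_1 to be this cycle. Lemma 4(a) follows from the first fact, with p the state reached after x on the cycle. Lemmas 6 and 7 use only this and the pigeonhole principle on a safe run.

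In Step 1 with j=1, the safe run on v^n repeats a state. So val(u′,v)=1 and a conflict occurs, as required. In Lemma 8, paths without a safe run from p share one extra profile, and there are still at most B=3N profiles. The rest is unchanged.

Minimising the final hypothesis completes the proof of Theorem 2. ∎

## 8. Deterministic hypotheses

**Lemma 10.** Fix d. From a chain H and a number b, one can build in time poly(|H|,|Σ|,b) a d-automaton that agrees with H on all lassos with period at most b.

*Proof.* First consider one language C(T). The automaton tracks M and repeatedly goes through λ=1,…,b|M|. For each λ it starts a clock modulo λ and tries the states q of T in turn.

To try q, it waits until the clock next shows 0. If the label of q is the current M-state, it simulates T from q until the simulation blocks. Only simulated transitions are safe. Every accepted word therefore lies in C(T).

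Conversely, let uv^ω∈C(T) with |v|≤b. The input and the run of M together have an eventual period λ≤b|M|. A rejecting run would treat this λ arbitrarily late. All trials in such a late treatment begin with the same M-state and the same remaining input. Some state of T with that label reads this input forever, so one trial never blocks. This is a contradiction.

Apply the construction to C_1⊇…⊇C_d and take the product. Give a transition priority j−1 if j is the first component in which it is significant, and priority d if there is none. On lassos with period at most b, the least recurring priority is the colour in H. ∎

*Proof of Theorem 1.* Run the learner of Theorem 2. Suppose it wants to submit a chain H with k states in total.

If ℓ≥2^k, submit an exact determinisation. For each C_j, use the standard breakpoint construction. It tracks M and the set of surviving safe runs. When the set becomes empty, it takes a significant transition and restarts from all correctly labelled states. The product has at most (k2^k)^d=poly(ℓ) states.

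If ℓ<2^k, submit the automaton of Lemma 10 with b=max(ℓ,1). If the counterexample is also a counterexample to H, pass it on. Otherwise its period exceeds ℓ, and we repeat with the new value of ℓ.

Each repetition increases ℓ. So there are finitely many repetitions for each H, and at most ℓ in total at any moment. The running time is therefore polynomial.

For PAC learning from lassos of length at most ℓ, replace the equivalence queries of Theorem 2 by random sampling, as in [1]. Then apply Lemma 10 with b=ℓ to the resulting chain. This does not change its error. ∎

## 9. Proof of Theorem 3

Kuperberg and Skrzypczak [14] give, over a fixed alphabet and for arbitrarily large k, a k-state HD co-Büchi automaton C whose language L needs 2^{Ω(k)} states in a deterministic co-Büchi automaton. Take C in the form used in Section 7.

**A random rewiring.** Arrange k² copies of the safe part of C in a cycle. For each copy and each residual of L, choose an *entry state* with that language, uniformly and independently. When a safe transition is missing, take a significant transition to the next copy, at the entry state of the correct residual.

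This defines a random deterministic automaton D with n=k³ states. Its current state always has, in C, the current residual as its language. Hence L(D)⊆L.

Fix uv^ω∈L. The *type* of a time after u consists of the position in v and the current residual. There are at most k|v| types, and each determines the remaining input and all later types. For each recurring type, some state with the right language reads the remaining input safely.

If D rejects, it enters the first copy at a time of recurring type, and then leaves all k² copies in turn. Fix this starting type. Given the choices in the earlier copies, each copy is never left with probability at least 1/k. A union bound over the types gives

Pr[D and L disagree on uv^ω] ≤ k|v|(1−1/k)^{k²} ≤ k|v|e^{−k}.  **(4)**

**Short counterexamples.** Let A be a deterministic co-Büchi automaton with s states and L(A)≠L. We claim that A and L disagree on a lasso of length O(sk²).

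If L⊈L(A), take a shortest lasso in C×A whose cycle is safe in C and not safe in A.

Otherwise choose α∈L(A)∖L. In the product of A with the residual automaton of L, let Z be the strongly connected set of transitions that α uses infinitely often. They are all safe in A.

Consider a state of Z, and a state q of C with the corresponding residual. Some path in Z from that state has no safe run from q, because α∉L. A shortest such path has length at most sk.

Concatenating at most k such paths blocks the safe runs from all states with the starting residual. Close the resulting path to a cycle in Z, and add a shortest access word. This lasso is accepted by A and is not in L, which proves the claim.

**The adversary.** Suppose a learner as in Theorem 3 exists, with p increasing. For large k, no hypothesis with at most p(n) states recognises L. Fix for each such hypothesis a counterexample of length at most ℓ_0=O(p(n)k²).

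Run the learner against L with these counterexamples for p(n,ℓ_0) steps, stopping if it submits a larger hypothesis. No hypothesis is confirmed. The lassos in the transcript have total length poly(k), and they are independent of D. By (4), D agrees with L on all of them with probability 1−o(1).

In that event, the same transcript arises with the teacher for D who returns the fixed counterexample whenever it is valid. Averaging over D, there is an n-state target on which the learner meets its bounds with probability o(1). This is a contradiction. ∎

## References

1. D. Angluin. Learning regular sets from queries and counterexamples. *Information and Computation* 75, 1987.
2. O. Maler, A. Pnueli. On the learnability of infinitary regular sets. *Information and Computation* 118, 1995.
3. M. Alluwayma, Y. Li, S. Schewe, Q. Tang. Efficient learning of weak deterministic Büchi automata. arXiv:2508.14274.
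4. D. Angluin, T. Antonopoulos, D. Fisman. Query learning of derived ω-tree languages in polynomial time. *LMCS* 15(3), 2019.
5. L. Bohn, C. Löding. Constructing deterministic ω-automata from examples by an extension of the RPNI algorithm. MFCS 2021.
6. A. Farzan, Y.-F. Chen, E. Clarke, Y.-K. Tsay, B.-Y. Wang. Extending automated compositional verification to the full class of omega-regular languages. TACAS 2008.
7. D. Angluin, D. Fisman. Learning regular omega languages. *Theoretical Computer Science* 650, 2016.
8. Y. Li, S. Schewe, Q. Tang. Angluin-style learning of deterministic Büchi and co-Büchi automata. IJCAI 2024.
9. D. Angluin, T. Antonopoulos, D. Fisman. Strongly unambiguous Büchi automata are polynomially predictable with membership queries. CSL 2020.
10. J. Michaliszyn, J. Otop. Learning infinite-word automata with loop-index queries. *Artificial Intelligence* 307, 2022.
11. C. Löding, I. Walukiewicz. Minimal history-deterministic co-Büchi automata: congruences and passive learning. LICS 2025; arXiv:2505.14304.
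12. A. Casares, K. Prakash, K. S. Thejaswini. History-deterministic Büchi automata are succinct. arXiv:2603.05380.
13. B. Abu Radi, O. Kupferman. Minimization and canonization of GFG transition-based automata. *LMCS* 18(3), 2022.
14. D. Kuperberg, M. Skrzypczak. On determinisation of good-for-games automata. ICALP 2015.
15. D. Angluin, M. Frazier, L. Pitt. Learning conjunctions of Horn clauses. *Machine Learning* 9, 1992.
16. R. Ehlers, S. Schewe. Natural colors of infinite words. FSTTCS 2022.
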